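# LARGE DEVIATIONS FOR REFLECTED BROWNIAN MOTION IN AN ORTHANT WITH AN ARBITRARY COMPLETELY-S REFLECTION MATRIX

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that every semimartingale reflected Brownian motion in an orthant satisfies a sample path large deviation principle. No uniqueness is assumed for the Skorokhod problem. The rate function is built from the spectral radii of Laplace operators attached to the faces, and it may differ from the one suggested by the contraction principle. Next we prove that the stationary distribution satisfies a large deviation principle with a good rate function if and only if it has an exponential moment, and we characterize this property by the paths of zero cost. In particular the principle holds in every dimension under the Dupuis–Williams stability condition.*

## 1. Introduction

Let $S=\mathbb R_+^d$, let $\theta\in\mathbb R^d$, let $\Gamma$ be a positive definite matrix, and let $R$ be a $d\times d$ matrix with columns $R^1,\dots,R^d$. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the euclidean scalar product and norm, $B(x,r)$ for the open balls, and $\mathbf 1=(1,\dots,1)$. A semimartingale reflected Brownian motion (SRBM) started at $x\in S$ is a continuous adapted $S$-valued process of the form
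$$Z(t)=x+\theta t+W(t)+\sum_{j=1}^d R^j\,Y_j(t).\tag{1}$$
Here $W$ is a centered Brownian motion with covariance $\Gamma$ in the underlying filtration. Each $Y_j$ is adapted, continuous and nondecreasing, starts at $0$, and increases only when $Z_j=0$.

*In all that follows $R$ is completely-S*: for each nonempty $K\subset\{1,\dots,d\}$, there is a vector $w\ge0$ such that $R_{KK}w>0$. This condition is necessary for the process to exist from every starting point [16], and it implies existence and uniqueness in law [17].

We study the large deviations, as $u\to+\infty$, of the paths $Z^u(t)=Z(ut)/u$, and of the measures $\pi(u\,\cdot)$ when $Z$ has a stationary distribution $\pi$. Suppose for a moment that the deterministic version of (1), called the Skorokhod problem, always has a unique solution. Then $Z$ is a continuous function of $W$, and Schilder's theorem gives a large deviation principle (LDP) for $Z^u$ by contraction. In this setting the LDP for $\pi$ was obtained by Majewski [13] for M-matrices, and by Dupuis and Ramanan [7] under a weaker condition.

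For a completely-S matrix this argument is not available. The Skorokhod problem may have several solutions [3], and even (1) may fail to have pathwise uniqueness [2]. Avram, Dai and Hasenbein [1] conjectured that $\pi$ still satisfies an LDP, and they proposed a variational formula for the rate function; see also [12, Conjecture 3]. As pointed out in [5, Section 2], the existence of an LDP for a general SRBM was itself unproved. This existence problem is the subject of the present paper.

In Section 2 we give conditions on the behavior of the process near each face which imply the sample path LDP. The reduction to local models follows the scheme introduced by Dupuis and Ellis [6] for queueing processes on a lattice.

In Section 3 we show that these conditions always hold. Each local model is a Markov additive process, and its rate function is the Legendre transform of a logarithmic spectral radius. Formulas of this kind are due to Ney and Nummelin [15], and to Ignatiouk-Robert [10, 11] for lattice processes with discontinuous statistics. On a lattice, a favorable piece of trajectory can be repeated because the chain can return to the exact state from which this piece started. This is impossible here, and we have no quantitative comparison between two starting points close to a corner. We overcome this by showing that a favorable piece can be started in the interior, where the parabolic Harnack inequality applies.

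The applications are given in Section 4. They concern the stationary distribution, the Green measure, and the explicit form of the rate function in codimension two. For instance, we shall obtain the following statement.

*Every SRBM satisfies a sample path LDP with a good rate function. If all the solutions of (1) with $W=0$ tend to the origin, then the measures $\pi(u\,\cdot)$ satisfy an LDP with speed $u$. Its rate function is Lipschitz, homogeneous of degree one, and positive outside the origin.*

The assumption of the second assertion is the stability condition of Dupuis and Williams [8]. In fact we only need an exponential moment of $\pi$, and this is necessary for the conclusion. We do not determine all the data for which our stationary rate function agrees with the formula of [1]. At the level of paths, the contraction formula can be wrong already in the quadrant (Subsection 4.3).

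We end with some definitions. For $J\subset\{1,\dots,d\}$ and $\kappa>0$, set
$$S_J=\{x\in\mathbb R^d: x_j\ge0\ \ \forall j\in J\},\qquad S_J^\kappa=S_J+\kappa\mathbf 1,\qquad E_J=\{x\in\mathbb R^d: x_j=0\ \ \forall j\in J\}.$$
The *local model* with index $J$ is the $S_J$-valued process defined by (1), with the sum restricted to $j\in J$. Its law is denoted by $\mathbb P^J_x$, and we write $\mathbb P_x$ when $J=\{1,\dots,d\}$. We also set
$$J(x)=\{j:x_j=0\},\qquad \gamma(a)=\langle a,\theta\rangle+\tfrac12\langle a,\Gamma a\rangle,\qquad \gamma^*(v)=\tfrac12\langle v-\theta,\Gamma^{-1}(v-\theta)\rangle .$$
The letters $c,C$ denote positive constants whose value may change from line to line.

## 2. A general criterion

The local models have the four properties below, which are proved in Appendix A.

**(P1)** The laws $\mathbb P_x^J$ are uniquely defined, strong Markov, and invariant under the translations of $E_J$. For $x\in S$, the laws $\mathbb P_x$ and $\mathbb P_x^J$ agree until a coordinate outside $J$ first vanishes.

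**(P2)** On every time interval, the oscillation of $Z$ is at most $C$ times that of $t\mapsto\theta t+W(t)$. Consequently, for $x\in S_J$, $t>0$ and $r\ge0$,
$$\mathbb P^J_x\Big(\sup_{s\le t}|Z(s)-x|\ge r\Big)\le C\,e^{Ct-cr^2/t}.$$

**(P3)** There is $p\in(0,1)$ such that $\mathbb P_x^J\big(Z(\kappa^2)\in S_J^\kappa\big)\ge p$ for all $x\in S_J$ and $\kappa\in(0,1]$.

**(P4)** For each $\kappa\in(0,1]$ there is $c_\kappa>0$ such that, for $x\in S_J$, $y\in S_J^\kappa$ and $t\ge3$,
$$\mathbb P_x^J\Big(|Z(t)-y|<\frac\kappa2,\ \ \sup_{s\le t}|Z(s)-x|\le|x-y|+C\Big)\ge c_\kappa\,e^{-C(t+|x-y|^2/t)},$$
where $C$ does not depend on $\kappa$.

**Hypothesis $\mathcal L$.** *For each $J$ there is a continuous function $L_J:E_J\to[0,+\infty)$ such that, for all $v\in E_J$ and $\varepsilon>0$:*

*(i)* $\displaystyle\lim_{\delta\to0}\limsup_{t\to\infty}\frac1t\log\sup_{x\in S_J,\,|x|\le\delta t}\mathbb P_x^J\big(|Z(t)-tv|\le\delta t\big)\le-L_J(v)$,

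*(ii)* $\displaystyle\lim_{\delta\to0}\liminf_{t\to\infty}\frac1t\log\inf_{x\in S_J,\,|x|\le\delta t}\mathbb P_x^J\Big(\sup_{s\le t}|Z(s)-sv|\le\varepsilon t\Big)\ge-L_J(v)$.

Compare (ii) with (P2), and (i) with (P4) for $x=0$ and $y=tv+\mathbf 1$. This gives
$$c|v|^2-C\le L_J(v)\le C(1+|v|^2).\tag{2}$$

Let $\varphi:[0,T]\to S$ be continuous. If $\varphi$ is differentiable at $t\in(0,T)$, then $\dot\varphi(t)\in E_{J(\varphi(t))}$, since a vanishing coordinate is at a minimum. We may therefore define
$$I_T(\varphi)=\int_0^TL_{J(\varphi(t))}\big(\dot\varphi(t)\big)\,dt\tag{3}$$
when $\varphi$ is absolutely continuous, and $I_T(\varphi)=+\infty$ otherwise. We call $I_T(\varphi)$ the cost of $\varphi$. The space $C([0,T],S)$ is equipped with the uniform norm $\|\cdot\|$.

**Theorem 1.** *Assume Hypothesis $\mathcal L$, and let $T>0$. Then $I_T$ is lower semicontinuous, and the sets $\{\varphi: I_T(\varphi)\le r,\ |\varphi(0)|\le r\}$ are compact.*

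*If $u_n\to\infty$ and $x_n/u_n\to x$, with $x_n\in S$, then the laws of $Z^{u_n}$ under $\mathbb P_{x_n}$ satisfy the LDP with speed $u_n$. The rate function is good. It equals $I_T$ on the paths started at $x$, and $+\infty$ elsewhere.*

By extracting convergent sequences of rescaled starting points, we deduce:

**Corollary 1.** *Under Hypothesis $\mathcal L$, for every $r>0$ and every closed set $\Phi$ of paths,*
$$\limsup_{u\to\infty}\frac1u\log\sup_{|x|\le ru}\mathbb P_x(Z^u\in\Phi)\le-\inf_\Phi I_T.$$

*Proof of Theorem 1.* Lemmas 1 and 2 below give matching bounds for small balls, hence a weak LDP [4, Theorem 4.1.11].

They also give lower semicontinuity. Indeed, if $\varphi_k\to\varphi$, each ball centered at $\varphi$ contains a ball centered at $\varphi_k$ for large $k$, so that $I_T(\varphi)\le\liminf_k I_T(\varphi_k)$. Compactness of the level sets then follows from (2) and Ascoli's theorem.

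By (P2), the $\frac14$-Hölder seminorm of $Z^u$ is at most $C$ times that of $t\mapsto\theta t+W(ut)/u$. The latter process has the law of $\theta t+u^{-1/2}W(t)$. Fernique's theorem thus gives exponential tightness, and the full LDP follows [4, Lemma 1.2.18]. $\square$

In the two lemmas, $\varphi\in C([0,T],S)$ is fixed and $g(t)$ denotes the integrand in (3).

**Lemma 1.** *We have* $\displaystyle\lim_{\varepsilon\to0}\limsup_{u\to\infty}\frac1u\log\sup_{x\in S}\mathbb P_x\big(\|Z^u-\varphi\|\le\varepsilon\big)\le-I_T(\varphi)$.

*Proof.* For $s<t$, set
$$A(s,t)=-\lim_{\varepsilon\to0}\limsup_{u\to\infty}\frac1u\log\sup_{x\in S}\mathbb P_x\Big(\sup_{r\le t-s}|Z^u(r)-\varphi(s+r)|\le\varepsilon\Big)\in[0,+\infty].$$
The Markov property gives $A(s,t)\ge A(s,r)+A(r,t)$ for $s<r<t$. By (P2),
$$A(s,t)\ge c\,\frac{|\varphi(t)-\varphi(s)|^2}{t-s}-C(t-s).$$
We may assume $A(0,T)<\infty$. Summing over arbitrary subdivisions, we see that $\varphi$ is absolutely continuous with $\dot\varphi\in L^2$.

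Let $t\in(0,T)$ be a point of differentiability, and set $J=J(\varphi(t))$ and $v=\dot\varphi(t)$. Fix $\delta>0$. For small $h$, the coordinates of $\varphi$ outside $J$ are positive on $[t,t+h]$, and $|\varphi(t+h)-\varphi(t)-hv|\le\delta h/2$.

For small $\varepsilon$, (P1) then allows us to replace $\mathbb P_x$ by $\mathbb P_x^J$ in the definition of $A(t,t+h)$. After translation by $-u\varphi(t)\in E_J$, the event in this definition implies
$$|Z(0)|\le\delta uh,\qquad |Z(uh)-uhv|\le\delta uh.$$
Hypothesis $\mathcal L$-(i) therefore yields $\liminf_{h\downarrow0}A(t,t+h)/h\ge g(t)$.

Consequently the derivative of the nonnegative nondecreasing function $A(0,\cdot)$ is at least $g$ almost everywhere. Hence $A(0,T)\ge\int_0^Tg$. $\square$

**Lemma 2.** *For every $\rho>0$, we have*
$$\lim_{\delta\to0}\liminf_{u\to\infty}\frac1u\log\inf_{|x/u-\varphi(0)|\le\delta}\mathbb P_x\big(\|Z^u-\varphi\|\le\rho\big)\ge-I_T(\varphi).$$

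*Proof.* We may assume $I_T(\varphi)<\infty$, so that $\dot\varphi\in L^2$ by (2). For $s<t$, let $\mathcal E_{s,t}^\varepsilon$ be the event
$$\sup_{r\le t-s}|Z^u(r)-\varphi(s+r)|\le\rho,\qquad |Z^u(t-s)-\varphi(t)|\le\varepsilon,$$
and set
$$D(s,t)=\sup_{\varepsilon>0}\ \inf_{\delta>0}\ \limsup_{u\to\infty}\Big(-\frac1u\log\inf_{|x/u-\varphi(s)|\le\delta}\mathbb P_x(\mathcal E^\varepsilon_{s,t})\Big).$$
We have $D(s,t)\le D(s,r)+D(r,t)$. To see this, apply the Markov property, taking as $\varepsilon$ for the first interval the $\delta$ chosen for the second one.

If the oscillation of $\varphi$ on $[s,t]$ is at most $\rho/3$, then (P4) with $\kappa=1$ and $y=u\varphi(t)+\mathbf 1$ gives
$$D(s,t)\le C\Big(t-s+\frac{|\varphi(t)-\varphi(s)|^2}{t-s}\Big)\le C\int_s^t(1+|\dot\varphi|^2).$$
With the convention $D(0,0)=0$, the function $D(0,t)-C\int_0^t(1+|\dot\varphi|^2)$ is thus finite and nonincreasing. It follows that $D(0,\cdot)$ is differentiable almost everywhere, and that $D(0,T)$ is at most the integral of its derivative. So it suffices to prove
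$$\limsup_{h\downarrow0}\frac{D(t,t+h)}h\le g(t)\tag{4}$$
at each $t\in(0,T)$ where $\varphi$ is differentiable.

Define $J$ and $v$ as in Lemma 1, fix $\eta\in(0,1)$, and let $h$ be small. We first require $Z^u$ to stay within $\eta h$ of $r\mapsto\varphi(t)+rv$ during the time $(1-\eta)h$. The coordinates outside $J$ are positive on this event. By (P1) and Hypothesis $\mathcal L$-(ii), its exponential cost, as $\delta\to0$, is at most $hL_J(v)$.

The remaining distance to $\varphi(t+h)$ is at most $(2+|v|)\eta h$. We cover it in time $\eta h$ by (P4), at a cost at most $C_v\eta h$. The whole path stays within $O(h)$ of $\varphi(t)$, so the constraint involving $\rho$ holds. Thus $D(t,t+h)\le h(L_J(v)+C_v\eta)$, and (4) follows by letting $\eta\to0$. $\square$

## 3. An operator procedure in the local models

In this section $J$ is fixed, and $Z_J=(Z_j)_{j\in J}$.

### 3.1. A Markov additive context

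By (P1), the local model is a Markov additive process. Its driving process is $Z_J$, and its additive component lies in $E_J$. The driving process may be transient, so we kill it outside a bounded set.

We identify $\xi\in\mathbb R_+^J$ with the point of $S_J$ whose other coordinates vanish. For $\alpha\in E_J$ and $M>0$, define the Laplace operators
$$\big(Q_t^{\alpha,M}f\big)(\xi)=\mathbb E^J_\xi\Big[e^{\langle\alpha,Z(t)\rangle}f(Z_J(t))\ ;\ \sup_{s\le t}|Z_J(s)|\le M\Big].$$
They act on the bounded Borel functions on $\{\xi\in\mathbb R_+^J:|\xi|\le M\}$. They are bounded by (P2), and they form a semigroup by (P1). The spectral radius of $Q_1^{\alpha,M}$ is $r_M(\alpha)=\lim_t\|Q_t^{\alpha,M}1\|_\infty^{1/t}$. We set
$$\Lambda_J(\alpha)=\sup_{M>0}\log r_M(\alpha).$$
For example, $\Lambda_\emptyset=\gamma$.

**Theorem 2.** *Hypothesis $\mathcal L$ holds for every completely-S matrix, with*
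$$L_J(v)=\sup_{\alpha\in E_J}\big(\langle\alpha,v\rangle-\Lambda_J(\alpha)\big).\tag{5}$$
*Consequently the conclusions of Theorem 1 hold for every SRBM.*

### 3.2. Construction of a repeatable block

For $v\in E_J$ and $\delta>0$, set
$$\ell_\delta(v)=-\limsup_{t\to\infty}\frac1t\log\sup_{|x|\le\delta t}\mathbb P_x^J\big(|Z(t)-tv|\le\delta t\big),\qquad \ell(v)=\sup_{\delta>0}\ell_\delta(v).\tag{6}$$
The function $\ell$ is nonnegative, and it is finite by (P4). It satisfies Condition $\mathcal L$-(i) by definition. Theorem 2 is then a consequence of Lemmas 4 and 5, which both rest on the next statement.

**Lemma 3.** *Let $v\in E_J$ and $\eta>0$. There exist $\tau,M>0$, $\kappa\in(0,1]$ and $y\in S_J^\kappa$ such that, with $U=B(y,\kappa/2)$,*
$$\inf_{x\in U}\mathbb P_x^J\Big(Z(\tau)\in U+\tau v,\ \ \sup_{s\le\tau}|Z(s)|\le M\Big)\ge e^{-\tau(\ell(v)+\eta)}.\tag{7}$$

*Proof.* Write $\ell=\ell(v)$ and fix $\delta\in(0,\frac12)$. Since $\ell_\delta(v)\le\ell$, there are arbitrarily large $t$, and points $x\in S_J$ with $|x|\le\delta t$, such that
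$$\mathbb P_x^J(Z(t)\in G)\ge e^{-t(\ell+\delta)},\qquad G=\{z\in S_J:|z-tv|\le\delta t\}.$$

We first move the starting point into the interior. By (P2), we can choose $\beta\in(0,\delta)$, independent of $t$, such that for large $t$
$$\mathbb P^J_x\Big(\sup_{s\le\beta t}|Z(s)-x|\ge\delta t\Big)\le e^{-t(\ell+1)}.$$
Let $\sigma$ be the first time in $\kappa^2\mathbb N$ at which $Z\in S_J^\kappa$. By (P3), we can choose $\kappa$, also independent of $t$, such that for large $t$
$$\mathbb P_x^J(\sigma>\beta t)\le(1-p)^{\lfloor\beta t/\kappa^2\rfloor}\le e^{-t(\ell+1)}.$$
The event $\{Z(t)\in G,\ \sigma\le\beta t,\ |Z(\sigma)|\le2\delta t\}$ then has probability at least $\frac12e^{-t(\ell+\delta)}$. Set $H(s,z)=\mathbb P_z^J(Z(s)\in G)$. The Markov property at $\sigma$ provides $y\in S_J^\kappa$ and $s\in[(1-\delta)t,t]$ such that
$$|y|\le2\delta t,\qquad H(s,y)\ge\tfrac12e^{-t(\ell+\delta)}.$$

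Next we replace the point $y$ by a ball. Until it leaves $B(y,\kappa)$, the process is a Brownian motion with drift. By the strong Markov property, the bounded nonnegative function $H$ solves
$$\partial_sH=\tfrac12\operatorname{tr}(\Gamma\,\nabla^2H)+\langle\theta,\nabla H\rangle\qquad\text{in }(0,\infty)\times B(y,\kappa).$$
The parabolic Harnack inequality [14] applies, since the constant drift is removed by an exponential factor. It gives
$$\forall z\in U,\qquad H(s+1,z)\ge c'_\kappa\,H(s,y),$$
where $c'_\kappa>0$ depends only on $\kappa$, $\theta$ and $\Gamma$.

Finally we return to a translate of $U$. Set $\tau=s+1+\delta t$, so that $t\le\tau\le(1+\delta)t+1$. The point $y+\tau v$ belongs to $S_J^\kappa$. For large $t$, its distance to any point of $G$ is at most $(4+|v|)\delta t$. Applying (P4) during the time $\delta t$, we get
$$\inf_{z\in U}\mathbb P_z^J\big(Z(\tau)\in U+\tau v\big)\ge\tfrac12c_\kappa c'_\kappa\,e^{-t(\ell+C_v\delta)},$$
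where $C_v$ does not depend on $\delta$, $\kappa$ or $t$.

Take $\delta$ with $C_v\delta<\eta$, and then $t$ large. Since $\tau\ge t$, the right-hand side is at least $2e^{-\tau(\ell+\eta)}$. With $\tau$ and $y$ now fixed, (P2) gives (7) for large $M$. $\square$

**Lemma 4.** *The function $\ell$ satisfies Condition $\mathcal L$-(ii). It is convex, hence continuous.*

*Proof.* Fix $v$ and $\eta$, and take $\tau,M,\kappa,y$ from Lemma 3. Let $\delta\in(0,1)$ and $|x|\le\delta t$, with $t$ large. Set
$$n=\lfloor(1-\delta)t/\tau\rfloor,\qquad t_0=t-n\tau\in[\delta t,\delta t+\tau).$$
By (P4), with probability at least $c_\kappa e^{-C_v\delta t}$, we have $Z(t_0)\in U+t_0v$ and $|Z(s)-sv|\le C_v\delta t$ for all $s\le t_0$.

We then apply (7) $n$ times, using invariance under $E_J$. During these blocks, $|Z(s)-sv|\le M+\tau|v|$. If $C_v\delta\le\varepsilon$, the liminf in $\mathcal L$-(ii) is thus at least $-\ell(v)-\eta-C_v\delta$. This proves the first assertion.

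Now let $\lambda\in(0,1)$ and $v_1,v_2\in E_J$. Starting at $0$, follow the velocity $v_1$ during the time $\lambda t$, and then $v_2$ during the time $(1-\lambda)t$. We use $\mathcal L$-(ii) on each piece, with the first tube narrow enough to provide admissible starting points for the second one. For every $\delta>0$ this gives
$$\ell_\delta\big(\lambda v_1+(1-\lambda)v_2\big)\le\lambda\ell(v_1)+(1-\lambda)\ell(v_2).\qquad\square$$

**Lemma 5.** *We have $\Lambda_J(\alpha)=\sup_{v\in E_J}(\langle\alpha,v\rangle-\ell(v))$. Consequently $\ell$ is the function (5).*

*Proof.* Iterating (7) from $y$ gives
$$\|Q_{n\tau}^{\alpha,M}1\|_\infty\ge\exp\big(n\tau(\langle\alpha,v\rangle-\ell(v)-\eta)-|\alpha|\big).$$
Hence $\Lambda_J(\alpha)\ge\langle\alpha,v\rangle-\ell(v)$ for all $v\in E_J$.

Conversely, fix $M,\eta,K>0$. By (P2), if $r$ is large, the event $\{|Z(t)|>rt\}$ contributes at most $e^{-Kt}$ to $Q_t^{\alpha,M}1$ for large $t$.

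Cover the compact set $\{v\in E_J:|v|\le r\}$ by finitely many balls $B(v_i,\delta_i/2)$, with $v_i\in E_J$, $\delta_i\le\eta$ and $\ell_{\delta_i}(v_i)\ge\ell(v_i)-\eta$. For large $t$, the conditions $|Z_J(t)|\le M$ and $|Z(t)|\le rt$ imply that $Z(t)/t$ lies in some $B(v_i,\delta_i)$. From (6) we obtain
$$\log r_M(\alpha)\le\max\Big\{-K,\ \max_i\big(\langle\alpha,v_i\rangle-\ell(v_i)\big)+\eta(1+|\alpha|)\Big\}.$$
Letting $K\to\infty$ and $\eta\to0$ gives the formula. The last assertion follows by convex duality, thanks to Lemma 4. $\square$

### 3.3. Comparison with the contraction formula

A formal use of the contraction principle would lead to (3) with the functions
$$L_J^0(v)=\min_{w\in\mathbb R_+^J}\gamma^*\Big(v-\sum_{j\in J}w_jR^j\Big).$$

**Proposition 1.**

*(i) We have $L_J\ge L_J^0$ on $E_J$.*

*(ii) Suppose that, for each $w\in(0,\infty)^J$, the Skorokhod problem with matrix $R_{JJ}$, starting point $0$ and input $t\mapsto-tR_{JJ}w$ has $t\mapsto tw$ as its only pushing function. Then $L_J=L_J^0$ on $E_J$.*

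*(iii) For $v,v'\in E_J$, we have $L_J(v+v')\le2L_J(v)+\langle v',\Gamma^{-1}v'\rangle$.*

*Proof.* (i) On the event in (6), the Gaussian vector $\theta+W(t)/t$ lies within $2\delta$ of the closed set $\{v-\sum_Jw_jR^j:w\ge0\}$. The Gaussian upper bound gives the claim as $\delta\to0$.

(ii) Let $w\in(0,\infty)^J$ and $m=v-\sum_Jw_jR^j$. By assumption, the only solution in $S_J$ started at $0$ with input $t\mapsto tm$ is $t\mapsto tv$. By the compactness property recalled in A.0, every solution started at $0$ with a nearby input is close to it. Schilder's lower bound gives $L_J(v)\le\gamma^*(m)$, and we take the infimum over $w$.

(iii) Since $v'\in E_J$, the process $Z(t)+tv'$ is a local model with drift $\theta+v'$. By Girsanov's theorem and uniqueness in law, its law on $[0,t]$ has a density with respect to $\mathbb P^J_x$, with second moment at most $e^{t\langle v',\Gamma^{-1}v'\rangle}$. The Cauchy–Schwarz inequality gives
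$$\mathbb P^J_x\big(|Z(t)-tv|\le\delta t\big)^2\le e^{t\langle v',\Gamma^{-1}v'\rangle}\ \mathbb P_x^J\big(|Z(t)-t(v+v')|\le\delta t\big),$$
and we conclude by (6). $\square$

Assertion (ii) shows that we recover the classical rate function when the local Skorokhod problems have unique solutions.

## 4. Application to three questions

We introduce the quasi-potential, in the sense of Freidlin and Wentzell [9]:
$$V(v)=\inf\{I_T(\varphi):\ T>0,\ \varphi(0)=0,\ \varphi(T)=v\},\qquad v\in S.$$
Dilating space and time by the same factor multiplies the cost by this factor. Hence $V$ is homogeneous of degree one. By concatenation,
$$V(\varphi(T))\le V(\varphi(0))+I_T(\varphi).\tag{8}$$
Applying (8) and (2) to segments run at unit speed, we see that $V$ is Lipschitz.

### 4.1. Application to the stationary distribution

A continuous function $\varphi:[0,\infty)\to S$ is called a *null path* if $I_T(\varphi)=0$ for all $T$.

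**Theorem 3.** *The following assertions are equivalent.*

*(a) Every null path tends to $0$.*

*(b) The SRBM has a stationary distribution $\pi$ such that $\int e^{a|x|}\,d\pi(x)<\infty$ for some $a>0$.*

*(c) The SRBM has a stationary distribution $\pi$, and the measures $\pi(u\,\cdot)$ satisfy an LDP with speed $u$ and a good rate function.*

*When they hold, this rate function is $V$, and $V(v)\ge c|v|$.*

Recall that a *fluid path* is a solution of (1) with $W=0$.

**Corollary 2.** *If every fluid path tends to $0$, then Assertions (a), (b) and (c) hold.*

*Proof.* Let $\varphi$ be a null path. By Proposition 1(i), $\dot\varphi(t)=\theta+Rw(t)$ almost everywhere, with $w(t)\ge0$ supported by $J(\varphi(t))$. The choice of $w(t)$ with minimal norm is measurable. It is bounded, by (2) and by (10) below. Thus $\varphi$ is a fluid path, with pushing function $\int_0^tw$. $\square$

Under the assumption of Corollary 2, the existence of $\pi$ is due to [8], and the exponential moment to Budhiraja and Lee [18].

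**Corollary 3.** *Assume (b). If $\alpha\in\mathbb R^d$ has a positive coordinate, then*
$$\lim_{u\to\infty}\frac1u\log\pi\{x:\langle\alpha,x\rangle>u\}=-\min\{V(v):v\in S,\ \langle\alpha,v\rangle=1\}.$$

Indeed, by homogeneity, $V$ has the same infimum on the open and on the closed half-space.

*Proof of Theorem 3.* If (c) holds, the level set of height $1$ of the rate function is contained in some ball $B(0,r)$. Then $\limsup_u u^{-1}\log\pi(|x|\ge ru)\le-1$, which gives (b). The other assertions follow from Lemma 6 and Propositions 2 and 3 below. $\square$

For $0<r<r'$, set $K_{r,r'}=\{x\in S:r\le|x|\le r'\}$. Let $m_{r,r'}(T)$ be the infimum of $I_T$ over the paths which stay in $K_{r,r'}$.

**Lemma 6.** *Assume (a). Then $m_{r,r'}(T)\to\infty$ as $T\to\infty$, and $V(v)\ge c|v|$.*

*Proof.* Suppose that $m_{r,r'}(T)=0$ for all $T$. Compactness of the level sets, lower semicontinuity and a diagonal extraction then give a null path in $K_{r,r'}$, contrary to (a). So $m_{r,r'}$ is positive somewhere. Since it is nonnegative and superadditive, it tends to infinity.

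Suppose next that $V(v)=0$ for some $v\ne0$. For each large $k$, there is a path from $0$ to $kv$ with cost at most $1/k$. Keep its part after the last visit to the unit sphere. By (2), the duration of this part tends to infinity with $k$. The same extraction gives a null path which stays outside $B(0,1)$, contrary to (a). Thus $V>0$ outside $0$, and we conclude by continuity and homogeneity. $\square$

**Proposition 2.** *Assertion (a) implies (b).*

*Proof.* By Lemma 6, there is a set $K_{r,r'}$ which contains all the points where $V$ takes one of its values on the unit sphere. Fix $T$ with $m_{r,r'}(T)>0$, and set
$$\Psi(\varphi)=\tfrac12V(\varphi(T))-\tfrac12V(\varphi(0)).$$
We claim that, for $x\in S$ with $|x|=1$,
$$\sup\{\Psi(\varphi)-I_T(\varphi):\varphi(0)=x\}<0.\tag{9}$$
By (8), $\Psi-I_T\le-I_T/2$. If (9) failed, compactness would give a path with $I_T(\varphi)=\Psi(\varphi)=0$. Along this path $V$ is nonincreasing by (8), hence constant. The path would stay in $K_{r,r'}$, which contradicts the choice of $T$.

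Set $F=e^{V/2}$. Suppose that $u_n=|x_n|\to\infty$ and $x_n/u_n\to x$. By homogeneity,
$$\frac{\mathbb E_{x_n}\big[F(Z(Tu_n))\big]}{F(x_n)}=\mathbb E_{x_n}\big[e^{u_n\Psi(Z^{u_n})}\big].$$
This tends to $0$ by Theorem 1, (9) and Varadhan's lemma [4, Theorem 4.3.1]. The moment condition of that lemma follows from (P2), since $V$ is Lipschitz. Setting $h(x)=T\max(|x|,1)$ and using (P2) for bounded $x$, we deduce
$$\forall x\in S,\qquad\mathbb E_x\big[F(Z(h(x)))\big]\le\tfrac12F(x)+C.$$

Define $\tau_0=0$ and $\tau_{n+1}=\tau_n+h(Z(\tau_n))$. The strong Markov property gives $\sup_n\mathbb E_0[F(Z(\tau_n))]<\infty$. On the other hand, the oscillation bound in (P2) and the inequality $V(x)\ge c|x|$ show that, for small $a>0$,
$$\mathbb E_x\int_0^{h(x)}e^{a|Z(s)|}\,ds\le C\,h(x)\,e^{a|x|+C(a+a^2)h(x)}\le CF(x).$$
Since $\tau_n\ge nT$, we obtain $\mathbb E_0\int_0^{nT}e^{a|Z(s)|}ds\le Cn$.

The normalized mean occupation measures are therefore tight. The process is Feller continuous [17], so each limit point is stationary. It has the required moment by Fatou's lemma. $\square$

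**Proposition 3.** *Assume (b). Then (a) holds, and $\pi(u\,\cdot)$ satisfies the LDP with the good rate function $V$.*

*Proof.* Choose a compact set $K$ with $\pi(K)>0$. If $O$ is open in $S$, stationarity gives, for every $T$,
$$\pi(uO)\ge\pi(K)\inf_{x\in K}\mathbb P_x\big(Z^u(T)\in O\big).$$
Lemma 2 then yields the lower bound $\liminf_u u^{-1}\log\pi(uO)\ge-\inf_OV$. Applying it to small balls and using the exponential moment, we get $V(v)\ge a|v|$. In particular $V$ is a good rate function.

Next we prove (a). Let $\varphi$ be a null path. The function $V\circ\varphi$ is nonincreasing, so either $\varphi$ tends to $0$, or it stays in some $K_{r,r'}$. In the second case we dilate it slowly. For $\varepsilon>0$, set
$$\psi(s)=e^{\varepsilon t}\varphi(t),\qquad s=\frac{e^{\varepsilon t}-1}\varepsilon.$$
Then $J(\psi(s))=J(\varphi(t))$ and $\dot\psi(s)=\dot\varphi(t)+\varepsilon\varphi(t)$. Since $\varphi(t)\in E_{J(\varphi(t))}$, Proposition 1(iii) gives $I_s(\psi)\le C\varepsilon^2r'^2s$. By (8),
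$$a\,r\,e^{\varepsilon t}\le V(\psi(s))\le V(\varphi(0))+C\varepsilon r'^2e^{\varepsilon t}.$$
This is impossible for small $\varepsilon$ and large $t$. Thus (a) holds.

It remains to prove the upper bound. Let $F\subset S$ be closed, and let $0<k<\inf_FV$. There is nothing to prove if this infimum vanishes. Set $r'=2k/a$, fix $r\in(0,r')$, and use Lemma 6 to choose $T$ with $m_{r,r'}(T)\ge k$. Cutting $[0,uT]$ into unit intervals, we deduce from stationarity, (b) and (P2) that
$$\mathbb P_\pi\big(\|Z^u\|>r'\big)\le(uT+1)\Big(\pi\big(|x|>ur'/2\big)+Ce^{-cu^2r'^2}\Big)=O\big(ue^{-ku}\big).$$

Let $\Phi$ be the closed set of paths such that $\|\varphi\|\le r'$ and $\varphi(T)\in F$. A path of $\Phi$ which stays in $K_{r,r'}$ has cost at least $k$. A path of $\Phi$ which visits $B(0,r)$ has cost at least $k-Cr$, by (8). Corollary 1 gives
$$\limsup_{u\to\infty}\frac1u\log\pi(uF)=\limsup_{u\to\infty}\frac1u\log\mathbb P_\pi\big(Z^u(T)\in F\big)\le-k+Cr.$$
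Let $r\to0$, and then $k\uparrow\inf_FV$. $\square$

### 4.2. Application to the Green measure

For $J=\{1,\dots,d\}$, the space $E_J$ is reduced to $0$. Set $\ell_*=L_J(0)$. This is the cost per unit time of remaining at the vertex.

**Corollary 4.** *Assume $\ell_*>0$, fix $x\in S$, and set $G(A)=\int_0^\infty\mathbb P_x(Z(t)\in A)\,dt$. For $F$ compact and $O$ open in $S$,*
$$\limsup_{u\to\infty}\frac1u\log G(uF)\le-\inf_FV,\qquad\liminf_{u\to\infty}\frac1u\log G(uO)\ge-\inf_OV.$$

*Proof.* By (6), there is $\delta>0$ such that $\mathbb P_x(|Z(t)|\le\delta t)\le e^{-\ell_*t/2}$ for large $t$. Take $T$ with $F\subset B(0,\delta T)$. The times $t\ge uT$ contribute $O(e^{-\ell_*uT/2})$ to $G(uF)$.

The earlier times contribute at most $uT$ times the probability that $Z^u$ meets $F$ during $[0,T]$. This is a closed set of paths, and those started at $0$ have cost at least $\inf_FV$. We apply Theorem 1 and let $T\to\infty$.

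For the lower bound, take a path from $0$ to a point of $O$. All sufficiently close paths spend a fixed positive time in $O$, so Lemma 2 applies. $\square$

### 4.3. Application to the faces of codimension two

For $K\subset J$ and $\alpha\in E_J$, set
$$\Lambda_{J,K}(\alpha)=\min\big\{\gamma(a):\ a-\alpha\in E_J^\perp,\ \ \langle a,R^j\rangle\le0\ \ \forall j\in K\big\}.$$
The constraints are feasible by (10). By Lagrange duality for this quadratic program,
$$\Lambda_{J,K}(\alpha)=\sup_{v\in E_J}\big(\langle\alpha,v\rangle-L_K^0(v)\big).$$

**Proposition 4.**

*(i) If $|J|\le1$, or if $|J|=2$ and $\det R_{JJ}>0$, then $L_J=L_J^0$ on $E_J$.*

*(ii) If $J=\{i,j\}$ and $\det R_{JJ}\le0$, then $\Lambda_J=\max\big(\Lambda_{J,\{i\}},\Lambda_{J,\{j\}}\big)$.*

*Proof.* (i) We check the condition of Proposition 1(ii). It is classical for $|J|\le1$. Take $J=\{1,2\}$ and $\Delta=\det R_{JJ}>0$. Let $z=R_{JJ}(y-tw)$ be a solution started at $0$, with $w>0$. It is Lipschitz by A.0.

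By (10), the vector $\mu=-R_{JJ}w$ has a negative coordinate, say $\mu_1$. At almost every time with $z_1>0$, we have $\dot y_1=0$, and one of two cases occurs. If $z_2>0$, then $\dot z_1=\mu_1<0$. If $z_2=0$, then $\dot z_2=0$ and $\dot z_1=-w_1\Delta/R_{22}<0$. Hence $z_1\equiv0$.

It follows that $\dot z_2=-w_2\Delta/R_{11}<0$ almost everywhere on $\{z_2>0\}$. So $z\equiv0$ and $y(t)=tw$.

(ii) Take again $J=\{1,2\}$. Let $v\in E_J$, let $x\in S$ satisfy $J(x)=J$, and let $e_2$ be the second basis vector. Apply the lower semicontinuity of $I_T$, for small $T$, to the paths $x+\varepsilon e_2+tv$ as $\varepsilon\downarrow0$. We get $L_J(v)\le L_{\{1\}}(v)=L^0_{\{1\}}(v)$. By Lemma 5, $\Lambda_J\ge\Lambda_{J,\{1\}}$, and the same holds for the index $2$.

For the converse, let $a^1$ and $a^2$ attain $\Lambda_{J,\{1\}}(\alpha)$ and $\Lambda_{J,\{2\}}(\alpha)$, and set $\lambda=\max(\gamma(a^1),\gamma(a^2))$. If one of these vectors satisfies both constraints, replace the other one by it. Otherwise $n=a^1-a^2\in E_J^\perp$ satisfies
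$$\langle n,R^1\rangle<0<\langle n,R^2\rangle.$$
The matrix $R_{JJ}$ is completely-S and $\Delta\le0$, so its four entries are positive. Therefore
$$n_1\Delta=R_{22}\langle n,R^1\rangle-R_{21}\langle n,R^2\rangle<0,\qquad n_2\Delta=R_{11}\langle n,R^2\rangle-R_{12}\langle n,R^1\rangle>0,$$
which gives $n_2<0<n_1$.

In both cases set $q(z)=\min(\langle a^1,z\rangle,\langle a^2,z\rangle)$. Tanaka's formula gives
$$q(Z(t))-q(Z(0))\le\int_0^t\langle a(s),dZ(s)\rangle,$$
where $a(s)=a^1$ if $\langle a^1-a^2,Z(s)\rangle\le0$, and $a(s)=a^2$ otherwise. The measures $dY_1$ and $dY_2$ do not charge $\{Z_1=Z_2=0\}$ (see A.0). Hence $a(s)=a^j$ for $dY_j$-almost every $s$, and the boundary terms are nonpositive.

Using the stochastic exponential of $\int\langle a,dW\rangle$, we obtain $\mathbb E^J_x[e^{q(Z(t))}]\le e^{q(x)+\lambda t}$. Since $q(z)-\langle\alpha,z\rangle$ is bounded on $\{|z_J|\le M\}$, this gives $\log r_M(\alpha)\le\lambda$ for all $M$. $\square$

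The rate function (3) is thus explicit for every SRBM in the quadrant.

*Example.* Let $d=2$, $\Gamma=\mathrm{Id}$, $\theta=(-1,-1)$, $R^1=(1,b)$ and $R^2=(b,1)$, with $b>1$. The path $\varphi\equiv0$ is a fluid path, so the contraction formula gives it zero cost. Here $\gamma(a)=\frac12|a-\mathbf 1|^2-1$, and Proposition 4(ii) gives the true cost
$$I_T(0)=\frac{(b-1)^2}{2(1+b^2)}\,T>0.$$

## 5. Conclusion

The completely-S condition, which is needed to define an SRBM, is also sufficient for its sample path large deviation principle. The proof uses uniqueness in law in place of continuity of the Skorokhod map. Its main step is the construction, in each local model, of a block which can be repeated at nearly optimal cost. For the stationary distribution, we obtain the principle under the weakest assumption compatible with a good rate function.

Two questions are not treated. If $\pi$ exists but has no exponential moment, the lower bound with rate $V$ still holds, but we do not prove a matching upper bound. On faces of codimension at least three, the rate function is given by the spectral formula (5), which we have not reduced to a finite-dimensional problem in general.

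## APPENDIX A. Complements on the local models

**A.0. Known results.**

Let $f$ be continuous with $f(0)=0$. A solution of the Skorokhod problem in $S_J$, with starting point $x$ and input $f$, is an $S_J$-valued function $z=x+f+\sum_{j\in J}R^jy_j$. The pushing functions $y_j$ are continuous and nondecreasing, start at $0$, and increase only when $z_j=0$. Each $R_{JJ}$ is completely-S, so the following results apply to every local model.

*Existence and uniqueness* [17, Theorem 1.3]. An SRBM exists from each starting point, and the law of $(Z,Y)$ is unique. These laws define a Feller continuous strong Markov process.

*Transposition* [16]. The transpose of $R$ is completely-S. Thus, for each nonempty $K$,
$$\exists\,a\in\mathbb R_+^K,\qquad R_{KK}^{\mathsf T}\,a>0.\tag{10}$$

*Boundary property* [16, Theorem 1]. Almost surely, the measures $dY_j$ do not charge the times at which two reflected coordinates vanish.

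*Oscillation inequality* [3], [19, Theorem 5.1]. There is $C$, depending only on $R$, such that every solution satisfies, on every interval,
$$\operatorname{osc}(z)+\operatorname{osc}(y)\le C\operatorname{osc}(f).\tag{11}$$

Property (P2) follows from (11) and the Gaussian tail of $\sup_{s\le t}|W(s)|$.

Inequality (11) also shows that solutions with a Lipschitz input are Lipschitz. By Ascoli's theorem it gives the following compactness property. If $x_n\to x$ and $f_n\to f$ uniformly, then any corresponding solutions form a relatively compact sequence, and each limit point is a solution for $(x,f)$.

**A.1. Proof of (P1).**

Write $W=AW_J+W'$, where $A$ is a constant matrix and $W'$ is an $E_J$-valued Brownian motion uncorrelated with $W_J$. The process $Z_J$ is an SRBM with matrix $R_{JJ}$, and $Z$ is a function of $x$ and $(Z_J,Y,W')$. Existence follows by taking $W'$ independent of $(Z_J,Y)$.

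For uniqueness it suffices to check that this independence always holds. Let $\mathcal E$ be the terminal value of the stochastic exponential of $\int\langle h,dW'\rangle$, where $h$ is a deterministic step function with compact support. Under the measure $\mathcal E\cdot\mathbb P$, the process $W_J$ is still a Brownian motion of the filtration. So the law of $(Z_J,Y)$ is unchanged. The variables $\mathcal E$ span a dense subspace of $L^2(\sigma(W'))$, and independence follows.

Uniqueness gives translation invariance and, as in [17], the strong Markov property.

Finally, stop an SRBM when a coordinate outside $J$ first vanishes, and continue it with the local model started at the stopping position. The resulting process is a local model, so it has law $\mathbb P_x^J$. $\square$

**A.2. Proof of (P3).**

**Lemma A.1.** *There is $\varepsilon_0>0$ with the following property. For every $J$, every $x\in S_J$ and every input such that $\sup_{s\le1}|f(s)-2s\mathbf 1|\le\varepsilon_0$, all the solutions satisfy $|z(1)-x-2\cdot\mathbf 1|\le1$.*

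*Proof.* Fix $J$, and consider solutions $(z^n,y^n)$ with arbitrary starting points $x^n$ and with inputs converging uniformly to $s\mapsto2s\mathbf 1$. It suffices to show that $y^n(1)\to0$.

By (11), along a subsequence, $y^n$ converges uniformly to a Lipschitz function $y$. We may also assume that $x_j^n\to\xi_j\in[0,+\infty]$ for each $j\in J$. If $\xi_j=+\infty$, then $y_j=0$. Otherwise
$$z_j(s)=\xi_j+2s+\sum_{k\in J}R_{jk}\,y_k(s)$$
is nonnegative, and $y_j$ is locally constant on $\{z_j>0\}$.

Let $s\in(0,1)$ be a point of differentiability of $y$, and set $K=\{j\in J:\dot y_j(s)>0\}$. For $j\in K$ we have $z_j(s)=0$, hence $\dot z_j(s)=0$. If $K$ were nonempty, all the coordinates of $R_{KK}\dot y_K(s)$ would equal $-2$. Taking the scalar product with the vector $a$ of (10) gives a contradiction. Thus $y=0$ for every subsequential limit. $\square$

We shall also use a classical estimate. For $r>0$ there is $C_r$ such that, for all $t\ge1$ and $v\in\mathbb R^d$,
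$$\mathbb P\Big(\sup_{s\le t}|\theta s+W(s)-sv|<r\Big)\ge e^{-t(C_r+\gamma^*(v))}.\tag{12}$$
It follows from the Cameron–Martin formula, Jensen's inequality on the symmetric event $\{\sup_{s\le t}|W(s)|<r\}$, and the lower bound $e^{-C_rt}$ for the probability of that event.

Now $s\mapsto Z(\kappa^2s)/\kappa$ solves the Skorokhod problem with input $\kappa\theta s+W(\kappa^2s)/\kappa$. This input is a Brownian motion with covariance $\Gamma$ and drift $\kappa\theta$. By (12), applied with this drift, it satisfies the condition of Lemma A.1 with a probability bounded below uniformly in $\kappa\le1$. On that event $Z(\kappa^2)\in S_J^\kappa$. $\square$

**A.3. Proof of (P4).**

We use three consecutive time intervals.

On $[0,1]$, impose the event of A.2 with $\kappa=1$. It has probability at least $p$. On this event $x'=Z(1)\in S_J^1$, and the path stays within $C$ of $x$ by (11).

On $[1,t-1]$, require the unreflected motion started at $x'$ to stay within $\frac14$ of the linear path from $x'$ to $y+\mathbf 1$. This path lies in $S_J^1$, so no reflection occurs. By (12), the conditional probability is at least $e^{-C(t+|x-y|^2/t)}$.

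On $[t-1,t]$, require the unreflected motion to stay at distance less than $\kappa/2$ from the linear path joining $Z(t-1)$ to $y$. This path has bounded length and lies in $S_J^\kappa$, so again no reflection occurs. By (12), the conditional probability is bounded below by a positive constant depending on $\kappa$.

On the intersection of the three events, $|Z(t)-y|<\kappa/2$ and the whole path stays within $|x-y|+C$ of $x$. $\square$
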